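# Voevodsky's motives with integral coefficients: modules, base change, and a counterexample

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Voevodsky's category of motives over any noetherian finite-dimensional base is the category of modules over his Eilenberg–MacLane spectrum. No prime is inverted and resolution of singularities is not used. The same holds for finite flat transfers. We then prove Voevodsky's base change conjecture at every point with perfect residue field. This identifies his spectrum with Spitzweck's over $\mathbb Z$ and many other bases. Finally, we show that the conjecture is false in general: for every prime $p$ it fails for a normal surface singularity over $\mathbb F_p(u,v)$, and so does the localization property of $\mathrm{DM}$.

## 1. Introduction

Base schemes are noetherian, separated and of finite Krull dimension. Let $\mathrm{DM}(S)$ be Voevodsky's stable category of motives with integral coefficients, built from Suslin–Voevodsky finite correspondences [SV, CD19]. There is an adjunction
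$$\gamma^*:\mathrm{SH}(S)\rightleftarrows \mathrm{DM}(S):\gamma_*,$$
and $\mathrm M_S=\gamma_*\mathbf 1$ is Voevodsky's Eilenberg–MacLane spectrum. Let $H\mathbb Z_S$ be Spitzweck's spectrum [Spi], which is stable under base change. There is a ring map $\mu_S:H\mathbb Z_S\to \mathrm M_S$, recalled in §2.

Three questions are basic to the theory.

1. Is a motivic spectrum with transfers the same thing as a module over $\gamma_*\mathbf 1$?
2. Is $f^*\mathrm M_S\to \mathrm M_{S'}$ an equivalence for every $f:S'\to S$? This is Conjecture 17 of [Voe02].
3. Does $\mathrm{DM}$ satisfy localization? That is, is $j_\sharp j^*\to \mathrm{id}\to i_*i^*$ a cofiber sequence for every closed immersion $i$ with open complement $j$? This is the missing axiom for the six operations on $\mathrm{DM}$ [CD19].

### Previous results

Röndigs–Østvær [RO] answered (1) over fields of characteristic zero. Hoyois–Kelly–Østvær [HKO] did so over perfect fields after inverting the characteristic. Cisinski–Déglise treated regular equicharacteristic bases with the characteristic inverted [CD15], and excellent geometrically unibranch bases rationally [CD19]. The strongest result is due to Zhang [Zha], who answers all three questions positively over any base **after inverting all residue characteristics**.

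For framed and finite syntomic transfers the analogous statements hold integrally [Hoy21, EHKSY2]. For finite flat transfers, Bachmann [Bac] answered (1) over a perfect field after inverting the characteristic. Shin [Shi] refined this to normed algebras under the same restriction on coefficients.

Bachmann–Elmanto–Morrow [BEM] prove base change for the zeroth slice of the sphere, which is $H\mathbb Z_S$. Bachmann–Hopkins [BHop] prove the Hopkins–Morel isomorphism for $H\mathbb Z_S$. These theorems do not identify $\mathrm M_S$. To my knowledge, with integral coefficients, (1) was open for $\operatorname{Spec}\mathbb F_p$, and (2) and (3) were open for $\operatorname{Spec}\mathbb F_p\to\operatorname{Spec}\mathbb Z$.

### New results

**Theorem A.** *For every base scheme $S$, the functor $\gamma^*$ induces a symmetric monoidal equivalence*
$$\mathrm{Mod}_{\mathrm M_S}(\mathrm{SH}(S))\simeq \mathrm{DM}(S).$$
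*Likewise, the category $\mathrm{SH}^{\mathrm{fflat}}(S)$ of spectra with finite flat transfers is the category of modules over the underlying spectrum of its unit. In particular, over a perfect field $k$ of any characteristic,*
$$\mathrm{DM}(k)\simeq \mathrm{Mod}_{H\mathbb Z}(\mathrm{SH}(k)),\qquad \mathrm{SH}^{\mathrm{fflat}}(k)\simeq \mathrm{Mod}_{\mathrm{kgl}}(\mathrm{SH}(k)),$$
*and Shin's equivalence $\mathrm{NAlg}_{\mathrm{kgl}}(\mathrm{SH}|k)\simeq \mathrm{NAlg}(\mathrm{SH}^{\mathrm{fflat}}|k)$ holds integrally.*

Say that $S$ is *of perfect type* if, for each $x\in S$, there is a regular local homomorphism $B\to\mathcal O^h_{S,x}$ from a noetherian local ring $B$ with perfect residue field.

**Theorem B.** *Let $S$ be a base scheme.*

1. *If $x\in S$ has perfect residue field, then $x^*\mathrm M_S\to \mathrm M_{k(x)}$ is an equivalence.*
2. *If $S$ is of perfect type, then $\mu_S$ is an equivalence and $\mathrm{DM}(S)\simeq\mathrm{Mod}_{H\mathbb Z_S}(\mathrm{SH}(S))$. Base change holds for all morphisms between schemes of perfect type, and localization holds for all closed immersions between them.*

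Schemes of perfect type include:

- $\operatorname{Spec}\mathbb Z$, orders in number fields, and smooth schemes over these;
- all $\mathbb Q$-schemes;
- regular schemes whose local rings are equicharacteristic or unramified;
- varieties with isolated singularities over perfect fields;
- strictly semistable schemes over a discrete valuation ring with perfect residue field.

**Theorem C.** *Let $p$ be any prime and $k=\mathbb F_p(u,v)$. There is a normal two-dimensional local scheme $S$, essentially of finite type over $k$, with closed point $i:\operatorname{Spec}k\to S$, such that*
$$i^*\mathrm M_S\to \mathrm M_k$$
*is not an equivalence. Localization in $\mathrm{DM}$ fails for $i$. Base change and localization also fail for a closed embedding of a normal affine fourfold over $\mathbb F_p$ into affine space.*

Thus Voevodsky's conjecture is false as stated, and the hypothesis on coefficients in [Zha] cannot be removed. I do not know whether $\mu_S$ is an equivalence for every regular $S$. The remaining case is that of ramified regular local rings of mixed characteristic with imperfect residue field.

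### Sources of the methods

Theorem A combines ambidexterity with the observation, used in [CD19], that forgetting transfers commutes with extension by zero.

Theorem B adapts Voevodsky's cancellation argument [Voe10] to henselian pairs. It then follows Suslin's strategy of combining cancellation with a birational vanishing statement [Sus]; see also [BF]. Henselization along a closed fiber is used for framed correspondences in [Hoy21, DKØ].

Theorem C starts from the fact that relative cycles can specialize with denominators, as in Merkurjev's example [SV, §3.5]. The new ingredient is a second specialization map, which detects a cycle whose ordinary specialization is zero.

## 2. Preliminaries

Write $c(X/T)$ for the group $c_{\mathrm{equi}}(X/T,0)$ of [SV], and put $c_S(T,X)=c(T\times_SX/T)$. We use the following facts.

**(R1)** Relative cycles with rational coefficients can be pulled back along arbitrary morphisms, compatibly with push-forward and composition. The support of a pullback lies in the preimage of the support. A relative cycle with finite support lies in $c(X/T)$ if and only if its specialization at every point of $T$ has integer coefficients. If $T$ is normal and connected, every integral closed subscheme finite and surjective over $T$ is a relative cycle, though its specializations may have denominators [SV, §§3.3–3.7].

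**(R2)** Suppose a Cartier divisor meets the support of an equidimensional relative cycle properly in every fiber. Then the intersection is a relative cycle, and its formation commutes with base change [Voe10, §3].

Let $e:\mathbb G_m\to\mathbb G_m$ be the constant map $1$. Let $\mathbb G$ be the summand of $\mathbb G_m$ defined by the idempotent correspondence $1-e$, and put
$$F_{n,S}=c_S(-,\mathbb G^{\otimes n}).$$
We regard presheaves of abelian groups as presheaves of Eilenberg–MacLane spectra. Write $\mathrm{SH}^{S^1}(S)$ for the category of $\mathbb A^1$-invariant Nisnevich sheaves of spectra.

The spectrum $\mathrm M_S$ is associated with the $\mathbb G_m$-prespectrum $(F_{n,S})_n$, whose bonding maps are $\delta\mapsto \mathrm{id}_{\mathbb G}\otimes\delta$. The base change maps are induced by pullback of cycles; see [CD19, §11.2] or [Zha, Proposition 2.2].

**Lemma 2.1.** *If $f:S'\to S$ is smooth, or is a regular morphism of affine base schemes, then $f^*\mathrm M_S\simeq \mathrm M_{S'}$.*

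*Proof.* The smooth case is clear. By Popescu's theorem, the other case follows from continuity of cycles: if $T=\lim T_\lambda$ is a cofiltered limit with affine transition maps, and all these schemes are noetherian, then
$$\operatorname{colim}c(X_\lambda/T_\lambda)=c(X/T).$$
Indeed, this gives $f^*F_{n,S}=F_{n,S'}$ already as presheaves. We recall the proof of continuity.

The set of points at which a relative cycle has nonzero specialization is constructible, by generic flatness and noetherian induction. If its preimage in $T$ is empty, so is its preimage in some $T_\lambda$. This proves injectivity.

For surjectivity, we may replace $X$ by a finite closed subscheme containing the support of the given cycle. On a proper cdh cover of $T$, the cycle is an integral combination of finite flat subschemes. The cover and these subschemes descend to some $T_\lambda$. By injectivity, the descent condition holds after increasing $\lambda$. Relative cycles on a finite scheme form a cdh sheaf [SV, §4.2], so the cycle descends. ∎

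The map $\mu_S$ comes from Hoyois's description of $H\mathbb Z_S$ as the framed suspension spectrum of $\mathbb Z$ [Hoy21, Theorem 21]. It is a ring map compatible with base change [Zha, Proposition 2.4]. Over a prime field it is a unital map between two copies of the zeroth slice of the sphere [Lev], hence an equivalence. By Lemma 2.1 it is an equivalence over every field.

## 3. Transfers are module structures

Let $D$ be $\mathrm{DM}$ or $\mathrm{SH}^{\mathrm{fflat}}$, with its adjunction $\gamma^*\dashv\gamma_*$. The functor $\gamma^*$ is symmetric monoidal and commutes with pullbacks and with $f_\sharp$ for smooth $f$. The functor $\gamma_*$ is conservative, preserves colimits, and commutes with smooth pullback. See [CD19, §§6.3, 11.1] and [Shi, §4].

Unstably, forgetting transfers preserves motivic equivalences and sifted colimits, and commutes with loops by the Tate sphere $\mathbf T$. Hence $\gamma_*$ can be computed levelwise on prespectra.

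Put $\Phi=\gamma_*\gamma^*$ and $E=\Phi(\mathbf 1)$. There are natural assembly maps
$$a_{A,B}:A\otimes\Phi B\to\Phi(A\otimes B),$$
compatible with smooth pullback and invertible when $A$ is dualizable. Call $A$ *good* if $a_A:=a_{A,\mathbf 1}$ is an equivalence. Good objects are closed under colimits and under tensoring with invertible objects.

**Lemma 3.1.** *For an open immersion $j:V\to P$ of base schemes, $\Phi(j_\sharp\mathbf 1)$ lies in the image of $j_\sharp$, and $j_\sharp\mathbf 1$ is good.*

*Proof.* Let $Y\in\mathrm{Sm}_V$. Let $T$ be a henselian local scheme of a smooth $P$-scheme, whose closed point does not lie over $V$. A finite $T$-scheme admitting a $P$-morphism to $Y$ has empty closed fiber, so it is empty. The presheaf of correspondences into $Y$ therefore has trivial stalk at $T$. Its sheafification is the extension by zero of its restriction to $V$.

The terms of the prespectrum defining $\Phi(j_\sharp\mathbf 1)$ are sifted colimits of such presheaves. This proves the first assertion. The source and target of $a_{j_\sharp\mathbf 1}$ now both lie in the image of $j_\sharp$, and this map is an equivalence over $V$. ∎

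**Lemma 3.2.** *Let $\pi:P\to S$ be smooth and projective. If $B\in\mathrm{SH}(P)$ is good, so is $\pi_*B$.*

*Proof.* Let $\eta$ and $\varepsilon$ be the unit and counit of $\pi^*\dashv\pi_*$, and put $A=\pi_*B$. Consider the exchange map
$$\chi:\ \Phi A\xrightarrow{\ \eta_{\Phi A}\ }\pi_*\pi^*\Phi A=\pi_*\Phi\pi^*A\xrightarrow{\ \pi_*\Phi\varepsilon_B\ }\pi_*\Phi B.$$
The composite $\chi\circ a_A$ is the projection equivalence $\pi_*B\otimes E\simeq\pi_*(B\otimes\pi^*E)$ followed by $\pi_*a_B$. It is therefore invertible. It suffices to show that $\chi$ has a left inverse.

We use ambidexterity in $\mathrm{SH}$ [Ayo; Hoy17, Theorem 6.9]. It gives an $\mathrm{SH}(S)$-linear equivalence
$$\pi_*\simeq\pi_\sharp(\omega\otimes-),$$
where $\omega$ is the inverse Thom spectrum of the tangent bundle. Under this equivalence, $\pi_*\pi^*A=\pi_\sharp\omega\otimes A$ and $\eta_A=\eta_{\mathbf 1}\otimes A$.

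For $C\in \mathrm{SH}(P)$, define
$$\theta_C:\ \pi_*\Phi C=\pi_\sharp(\omega\otimes\Phi C)\to\pi_\sharp\Phi(\omega\otimes C)\to\Phi\pi_\sharp(\omega\otimes C)=\Phi\pi_*C.$$
The first arrow is assembly, and the second is the mate of $\Phi\pi^*\simeq\pi^*\Phi$.

For $C=\pi^*A$, the projection formula identifies $\theta_C$ with $a_{\pi_\sharp\omega,A}$. Indeed, their adjoints agree by naturality of assembly for the map $\omega\to\pi^*\pi_\sharp\omega$. Naturality of assembly for $\eta_{\mathbf 1}$ then gives
$$\theta_{\pi^*A}\circ\eta_{\Phi A}=\Phi(\eta_A).$$
Finally, naturality of $\theta$ and the triangle identity give
$$\theta_B\circ\chi=\Phi(\pi_*\varepsilon_B)\circ\theta_{\pi^*A}\circ\eta_{\Phi A}=\Phi(\pi_*\varepsilon_B\circ\eta_{\pi_*B})=\mathrm{id}.\qquad∎$$

**Proof of Theorem A.** Let $V\subset\mathbb A^n_S$ be open. Consider $j:V\to\mathbb P^n_S$ and $\pi:\mathbb P^n_S\to S$. By the two lemmas,
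$$\pi_*j_\sharp\mathbf 1\simeq \mathbf T^{-n}\otimes\Sigma^\infty_+V$$
is good. Hence $\Sigma^\infty_+V$ is good.

Every smooth $S$-scheme is Zariski locally a closed subscheme $X$ of such a $V$, with trivial normal bundle of some rank $c$. Homotopy purity gives a cofiber sequence
$$\Sigma^\infty_+(V\smallsetminus X)\to\Sigma^\infty_+V\to \mathbf T^c\otimes\Sigma^\infty_+X.$$
So $\Sigma^\infty_+X$ is good. The shifts and twists of these objects generate $\mathrm{SH}(S)$, so every object is good.

Thus the unit of the adjunction $\mathrm{Mod}_E(\mathrm{SH}(S))\rightleftarrows D(S)$ is invertible on free modules. The right adjoint preserves colimits and is conservative, so the adjunction is an equivalence.

For finite flat transfers over a perfect field, $E\simeq\mathrm{kgl}$ integrally [Bac, Theorem 4.2]. Give it the normed structure of $\gamma_*\mathbf 1$. The comparison functor from modules is norm monoidal [Shi, §§3.1, 6.3]. It is an equivalence over every smooth $k$-space, because goodness is Nisnevich local on the base. It therefore induces an equivalence on normed algebras. ∎

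**Remark 3.3.** *Localization for $i:Z\to S$ implies base change for $i$* (compare [CD19, §11.4]). Apply $i^*\gamma_*$ to the cofiber sequence $j_\sharp\mathbf 1\to\mathbf 1\to i_*\mathbf 1$. The first term vanishes by Lemma 3.1, and the second arrow becomes $i^*\mathrm M_S\to\mathrm M_Z$.

## 4. Base change at perfect points

In §§4.1–4.3, $S$ is the spectrum of a noetherian local ring, with maximal ideal $\mathfrak m$ and closed point $i:s=\operatorname{Spec}k\to S$. The field $k$ is arbitrary until §4.4.

For a smooth affine $S$-scheme $T$, let $T^h$ be its henselization along $T_s$. A *neighbourhood* of $T_s$ is an affine étale $W\to T$ with $W_s=T_s$. For a presheaf $F$, put
$$F^h(T)=\operatorname{colim}_W F(W),$$
where $W$ runs over these neighbourhoods.

### 4.1 A formula for pullback

For a presheaf of spectra $F$, let $i^\flat F$ be the left Kan extension of its restriction to smooth affine $S$-schemes along $T\mapsto T_s$. Put
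$$G(F)=|i^\flat F(-\times\Delta^\bullet)|.$$
The motivic localization of $G(F)$ is the pullback $i^*F\in\mathrm{SH}^{S^1}(k)$.

**Lemma 4.1.** *Let $T$ be smooth and affine over $S$.*

(a) *For $X$ smooth and affine over $S$, the map $X((T\times\Delta^\bullet)^h)\to X(T_s\times\Delta^\bullet)$ is a trivial Kan fibration.*

(b) *The natural map $|F^h(T\times\Delta^\bullet)|\to G(F)(T_s)$ is an equivalence.*

(c) *Suppose $F$ is a presheaf of abelian groups with transfers. Then there is an additive, $\mathbb A^1$-invariant presheaf of connective spectra $G'$ on $\mathrm{Sm}_k$ with framed transfers, and a map $G(F)\to G'$ that is an equivalence on every such $T_s$.*

*Proof.* (a) Let $A_m=\mathcal O((T\times\Delta^m)^h)$, and let $t=t_0\cdots t_m$ be the product of the barycentric coordinates. Henselization is flat and commutes with quotients. So the $m$-th matching ring of $A_\bullet$ is $A_m/(t)$, and similarly modulo $\mathfrak m$.

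Since $X$ is affine, the required lifting property is surjectivity of
$$X(A_m)\to X\bigl(A_m/((t)\cap\mathfrak mA_m)\bigr).$$
This holds because smooth affine schemes have the lifting property for henselian pairs.

(b) Both sides preserve colimits in $F$. For $F=\Sigma^\infty_+X$, apply (a).

(c) Taking fundamental cycles gives $F$ finite syntomic transfers. Let $F'$ be its left Kan extension along
$$\mathrm{Corr}^{\mathrm{fsyn}}(\mathrm{SmAff}_S)\to\mathrm{Corr}^{\mathrm{fsyn}}(\mathrm{Sm}_k).$$
It is additive and grouplike, and has framed transfers by restriction. Put $G'=|F'(-\times\Delta^\bullet)|$. By (b), it suffices to prove that $|F^h(T\times\Delta^\bullet)|\to G'(T_s)$ is an equivalence.

This assertion makes sense for every additive presheaf of spaces with finite syntomic transfers, and is stable under sifted colimits. So we may assume that $F$ is represented by a smooth affine $X$.

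Then $F$ and $F'$ are restrictions of the stack $\mathcal X$ of finite syntomic schemes equipped with a map to $X$. This stack is smooth with quasi-affine diagonal. By [EHKSY2, A.0.4], such a stack, as a presheaf on all affine $S$-schemes, is a colimit of smooth affine $S$-schemes. Hence (a) gives
$$|\mathcal X((T\times\Delta^\bullet)^h)|\simeq|\mathcal X(T_s\times\Delta^\bullet)|.\qquad∎$$

### 4.2 Cancellation for henselian pairs

For smooth affine $T$ and $Y$, consider the simplicial abelian group
$$K(T,Y)=c_S(-,Y)^h(T\times\Delta^\bullet).$$
Finite correspondences act in both variables, because a scheme finite over a henselian pair is again henselian. In particular, $K$ extends to summands such as $\mathbb G\otimes T$.

**Lemma 4.2.** *The map $\mathrm{id}_{\mathbb G}\otimes-:K(T,Y)\to K(\mathbb G\otimes T,\mathbb G\otimes Y)$ is a quasi-isomorphism.*

*Proof.* We first construct henselian versions of Voevodsky's operators $\rho_N$.

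Let $U$ be smooth and affine, let $W$ be a neighbourhood of $(\mathbb G_m\times U)_s$, and let $\delta\in c_S(W,\mathbb G_m\times Y)$ have support $\Gamma$. Let $t_1,t_2$ be the source and target coordinates on $\mathbb G_m$. For $N\ge1$, put
$$D_N^+=\{t_1^{N+1}=1\},\qquad D_N^-=\{t_1^{N+1}=t_2\}.$$
The set $\Gamma_s\cap D_N^+$ is finite over $U_s$. Call $\delta$ *$N$-admissible* if $\Gamma_s\cap D_N^-$ is also finite over $U_s$. The $N$-admissible elements form a subgroup and are stable under pullback in $U$.

Every $\delta$ is $N$-admissible for all large $N$. Indeed, on $\Gamma_s$ both $t_2$ and $t_2^{-1}$ satisfy monic equations over $\mathcal O(U_s)[t_1^{\pm1}]$. Substituting $t_2=t_1^{N+1}$ with $N$ large makes $t_1$ and $t_1^{-1}$ integral over $\mathcal O(U_s)$.

An affine finite type $U^h$-scheme whose special fiber is finite over $U_s$ splits uniquely into a finite $U^h$-scheme and a scheme with empty special fiber. To see this, apply Zariski's main theorem to the quasi-finite locus and lift idempotents. Thus, if $\delta$ is $N$-admissible, after replacing $U$ by a neighbourhood of $U_s$ we have
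$$\Gamma\cap(D_N^+\cup D_N^-)=\Gamma^{f}\sqcup\Gamma',$$
with $\Gamma^f$ finite over $U$ and $\Gamma'_s=\varnothing$.

Regard $\delta$ as a relative cycle of dimension one over $U$. Intersect it with $D_N^+-D_N^-$ on the complement of $\Gamma'$, and push forward to $U\times Y$. By (R2) the result is a relative cycle. Its specializations are integral, since they are intersections of integral cycles with a Cartier divisor. We obtain
$$\rho_N(\delta)\in c_S(-,Y)^h(U).$$

Uniqueness of the splitting over $U^h$ shows that $\rho_N$ is well defined, additive, and natural in $U$. It commutes with tensoring by $\mathrm{id}_{\mathbb G}$ in a new variable. Moreover,
$$\rho_N(\mathrm{id}_{\mathbb G}\otimes\delta')=\delta',$$
because $D_N^+-D_N^-$ has degree one on the diagonal of $\mathbb G_m$ and restricts to zero on $t_2=1$.

*Injectivity on homology.* If $\mathrm{id}_{\mathbb G}\otimes\delta'=\partial\beta$, then $\delta'=\partial\rho_N\beta$ for large $N$.

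*Surjectivity on homology.* The transposition $\tau$ of $\mathbb G\otimes\mathbb G$ is $\mathbb A^1$-homotopic to $-1$. A homotopy from $1+\tau$ to zero is given by the finite flat cover
$$z^2-\bigl(\lambda(x+y)+(1-\lambda)(1+xy)\bigr)z+xy=0$$
of $\mathbb A^1\times\mathbb G_m^2$, mapped to $\mathbb G_m^2$ by $(z,xy/z)$.

Let $\varphi$ be a cycle of the complex $K(\mathbb G\otimes T,\mathbb G\otimes Y)$. Define
$$\varphi_1,\varphi_2\in K(\mathbb G^{\otimes2}\otimes T,\mathbb G^{\otimes2}\otimes Y)$$
by letting $\varphi$ use the first, respectively second, copy of $\mathbb G$, with the identity on the other copy. Then $\varphi_1=\tau\varphi_2\tau$, so $\varphi_1-\varphi_2$ is a boundary. Apply $\rho_N$ in the first variable, for large $N$, and project to the summand $K(\mathbb G\otimes T,\mathbb G\otimes Y)$. We find that $\mathrm{id}_{\mathbb G}\otimes\rho_N\varphi-\varphi$ is a boundary. ∎

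### 4.3 Birational vanishing

**Lemma 4.3.** *Let $\mathcal N$ be an $\mathbb A^1$-invariant presheaf of spectra on $\mathrm{Sm}_S$. Suppose it inverts every open immersion that is dense on special fibers. Then $\mathrm{map}(F_{n,S},\mathcal N)=0$ for $n\ge1$.*

*Proof.* Let $\mathcal W$ be the class of maps of presheaves of spaces inverted by $\mathrm{map}(\Sigma^\infty_+-,\mathcal N)$. It is closed under colimits, satisfies two-out-of-three, and contains all projections $Q\times\mathbb A^n\to Q$.

Fix $r,m\ge0$. Let $Q'(T)$ be the set of tuples
$$(\delta_1,\dots,\delta_r;\ \Gamma_0\subset\dots\subset\Gamma_m),$$
where the $\Gamma_j$ are closed subsets of $\mathbb A^n_T$ finite over $T$, and the $\delta_j\in c_S(T,\mathbb A^n)$ are supported on $\Gamma_0$. Let $Q\subset Q'$ be the subpresheaf defined by $\Gamma_m\subset\mathbb G_m^n\times T$.

The group $\mathbb A^n$ acts on $Q'$ by translation. Let $Q''\subset Q'\times\mathbb A^n$ be the preimage of $Q$ under the action. The pullback of the projection $Q''\to Q'$ along any section $T\to Q'$ is an open subscheme of $T\times\mathbb A^n$, since $\Gamma_m$ is finite. This open subscheme is dense in every fiber over $T$, so its map to $T$ lies in $\mathcal W$.

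By universality of colimits, $Q''\to Q'$ lies in $\mathcal W$. Hence so does the inclusion $Q''\to Q'\times\mathbb A^n$. Shearing identifies this inclusion with $Q\times\mathbb A^n\to Q'\times\mathbb A^n$. Therefore $Q\to Q'$ lies in $\mathcal W$.

Now take the geometric realization in $m$. For fixed cycles, the poset of possible supports has a least element. We conclude that
$$c_S(-,\mathbb G_m^n)^r\to c_S(-,\mathbb A^n)^r$$
lies in $\mathcal W$ for all $r$.

The iterated bar construction builds the Eilenberg–MacLane spectrum of an abelian group naturally from its finite powers, using colimits and desuspensions. Thus $\mathrm{map}(-,\mathcal N)$ inverts the map of Eilenberg–MacLane presheaves $c_S(-,\mathbb G_m^n)\to c_S(-,\mathbb A^n)$.

The degree map $c_S(-,\mathbb A^n)\to\mathbb Z$ is an $\mathbb A^1$-homotopy equivalence. So $\mathrm{map}(-,\mathcal N)$ kills the degree-zero summand of $c_S(-,\mathbb G_m^n)$, of which $F_{n,S}$ is a retract. ∎

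### 4.4 Proof of Theorem B

We use strict homotopy invariance for framed presheaves, due to Garkusha–Panin [GP], in the following form [EHKSY1, §§3.4–3.5].

**(SI)** *Let $k$ be perfect, and let $G'$ be an additive, $\mathbb A^1$-invariant presheaf of connective spectra on $\mathrm{Sm}_k$ with framed transfers. Then $L_{\mathrm{Nis}}G'$ is $\mathbb A^1$-invariant, and $L_{\mathrm{Nis}}\Omega_{\mathbb G_m}G'\simeq\Omega_{\mathbb G_m}L_{\mathrm{Nis}}G'$.*

**Proposition 4.4.** *If $S$ is local with perfect residue field $k$, then $i^*F_{n,S}\to F_{n,k}$ is an equivalence in $\mathrm{SH}^{S^1}(k)$ for all $n\ge0$.*

*Proof.* Put $G_n=G(F_{n,S})$. Every smooth $k$-scheme is Zariski locally of the form $T_s$ with $T$ smooth affine over $S$, and these schemes are stable under products with $\mathbb G_m$. Lemma 4.1(c) and (SI) therefore give
$$i^*F_{n,S}=L_{\mathrm{Nis}}G_n,\qquad \Omega_{\mathbb G_m}i^*F_{n,S}=L_{\mathrm{Nis}}\Omega_{\mathbb G_m}G_n.$$
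By Lemmas 4.1(b) and 4.2, the bonding map $G_n\to\Omega_{\mathbb G_m}G_{n+1}$ is an equivalence on every $T_s$. Hence
$$i^*F_{n,S}\simeq\Omega_{\mathbb G_m}i^*F_{n+1,S}.$$
The same holds with $S$ replaced by $\operatorname{Spec}k$. So the cofibers $C_n$ of $i^*F_{n,S}\to F_{n,k}$ satisfy $\Omega_{\mathbb G_m}C_{n+1}\simeq C_n$.

We have $C_0=0$, because $F_0$ is the constant sheaf $\mathbb Z$. Suppose $n\ge1$ and $C_{n-1}=0$. Then $\Omega_{\mathbb G_m}C_n=0$.

Since $k$ is perfect, the complement of a dense open in a smooth $k$-scheme has a stratification by smooth subschemes with trivial normal bundles of positive rank. Homotopy purity shows that $C_n$ inverts dense open immersions.

Apply Lemma 4.3 over $S$ to $i_*C_n$, and over $k$ to $C_n$. It gives
$$\mathrm{map}(i^*F_{n,S},C_n)=0=\mathrm{map}(F_{n,k},C_n).$$
Thus $\mathrm{map}(C_n,C_n)=0$, and $C_n=0$. ∎

Part (1) of Theorem B follows by localizing at $x$, using Lemma 2.1, and stabilizing.

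For part (2), let $B\to\mathcal O^h_{S,x}$ be as in the definition of perfect type. By Lemma 2.1, the spectrum $\mathrm M$ over $\mathcal O^h_{S,x}$ is the pullback of both $\mathrm M_S$ and $\mathrm M_B$. Part (1) for $B$, together with base change for fields, gives $x^*\mathrm M_S\simeq\mathrm M_{k(x)}$. Thus $x^*\mu_S$ is an equivalence for every $x$.

Pullbacks to residue fields are jointly conservative on $\mathrm{SH}(S)$ [BH, Proposition B.3], so $\mu_S$ is an equivalence. Theorem A now identifies $\mathrm{DM}(S)$ with $H\mathbb Z_S$-modules, compatibly with pullback. Base change and localization follow from the corresponding properties of $H\mathbb Z$ and its modules. ∎

For the examples listed in the introduction, choose $B$ as follows.

- At a point with perfect residue field, take the local ring itself.
- At a regular equicharacteristic or unramified point, take a prime field or $\mathbb Z_{(p)}$.
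- At a point of the special fiber of a strictly semistable scheme over $(V,\varpi)$, take the local ring at the origin of $V[t_1,\dots,t_r]/(t_1\cdots t_r-\varpi)$. Here $r$ is the number of components through the point.

Finally, a smooth scheme over a scheme of perfect type is again of perfect type.

## 5. The counterexample

Fix a prime $p$. Put $k=\mathbb F_p(u,v)$ and $L=k(u^{1/p},v^{1/p})$. All differential forms in this section are absolute.

### 5.1 The surface

Let $\Lambda=k[y,z]_{(y,z)}$ and
$$Z=\operatorname{Spec}\Lambda[a,b]\big/\bigl(a^p-y^{p-1}a-y-u,\ \ b^p-z^{p-1}b-z-v\bigr).$$
This scheme is finite flat over $\Lambda$. It is local, with maximal ideal $(y,z)$ and closed point $x=\operatorname{Spec}L$. The partial derivatives $y^{p-2}a-1$ and $z^{p-2}b-1$ are units. Hence $(a,b):Z\to\mathbb G^2_{m,k}$ is essentially étale.

Define an automorphism of order $p$ by
$$\sigma(a,b,y,z)=(a+y,\ b+z,\ y,\ z).$$
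Its fixed scheme is $x$. The quotient $Y=Z/\langle\sigma\rangle$ is a normal local surface, and $Z\to Y$ is étale of degree $p$ away from the closed point.

**Lemma 5.1.** *Let $K/k$ be a separable extension. Let $(R,\mathfrak n)$ be a local ring essentially étale over $Z_K$, with $\mathfrak n=(y,z)$ and residue field $KL=K\otimes_kL$. Suppose $\sigma$ extends $K$-linearly to $R$. If $f\in R$ satisfies $\sigma f-f\in\mathfrak n^2$, then its residue $\bar f$ lies in $K$.*

*Proof.* The automorphism $\sigma$ is trivial on the residue field. So $f\mapsto\sigma f-f$ defines a $K$-derivation $R\to\mathfrak n/\mathfrak n^2$. It kills $y$ and $z$, hence factors through $KL$. The resulting derivation
$$KL\to KL\cdot y\oplus KL\cdot z$$
sends $u^{1/p}\mapsto y$ and $v^{1/p}\mapsto z$. Its kernel is $K$. ∎

In particular, $Y$ has residue field $k$. Define
$$h=uy^{2p}+vz^{2p},\qquad S=\operatorname{Spec}\mathcal O(Y)[w]/(w^p-h).$$
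The projection $q:S\to Y$ is finite flat and radicial of degree $p$. The scheme $S$ is local, with closed point $s=\operatorname{Spec}k$.

Away from the closed point, $Y$ is essentially smooth over $k$, and $dh=y^{2p}du+z^{2p}dv$ vanishes nowhere. So $S\smallsetminus s$ is regular. Also $S$ is Cohen–Macaulay, being finite flat over a normal surface. By Serre's criterion, $S$ is normal.

### 5.2 The cycle

The functions $a,b$ embed $Z$ as a closed subscheme of $Y\times\mathbb G_m^2$. Consider the relative cycles
$$\beta=[Z],\qquad \xi=[Y\times_k x]$$
over $Y$. They have degrees $p$ and $p^2$. Put
$$\alpha=q^*\Bigl(\beta-\frac1p\,\xi\Bigr).$$

**Lemma 5.2.** *We have $\alpha\in c_S(S,\mathbb G_m^2)$ and $\alpha_s=0$.*

*Proof.* The specialization of $\beta$ at the closed point is supported on $x$ and has degree $p$. It therefore equals $\frac1p[x]$, and $\alpha_s=0$.

Let $t\ne s$ be a point of $S$. The specialization of $\beta$ at $t$ is integral, because $Z\to Y$ is étale there. One of $y,z$ is nonzero in $k(t)$. The equation $w^p=uy^{2p}+vz^{2p}$ then shows that
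$$[k(t)(u^{1/p},v^{1/p}):k(t)]\le p.$$
The local Artin algebra $k(t)\otimes_kL$ has dimension $p^2$, so its length is divisible by $p$. Thus $\frac1p\xi_t$ is integral. Now apply (R1). ∎

### 5.3 A second specialization map

Let $\nu(n)$ be the sheaf of closed $n$-forms fixed by the Cartier operator. We use two standard facts [GL; MVW, Lecture 5].

- The spectrum $H\mathbb F_p\in\mathrm{SH}(k)$ is the $\Omega_{\mathbb G_m}$-spectrum with terms $R\Gamma_{\mathrm{Nis}}(-,\nu(n))$ and bonding maps $\operatorname{dlog}t\wedge-$. In particular, $\nu(n)$ is $\mathbb A^1$-invariant.
- For $X$ essentially smooth over $\mathbb F_p$, there is a natural symbol map $c(X\times\mathbb G_m^n/X)\to\nu(n)(X)$. Over a field $F$, it sends a closed point with residue field $F'$ and coordinates $g_1,\dots,g_n$ to $\operatorname{dlog}N_{F'/F}\{g_1,\dots,g_n\}$.

Let $P$ be a smooth affine $k$-scheme, $W$ a neighbourhood of $P$ in $P\times_kS$, and $\delta\in c_S(W,\mathbb G_m^n)$. Since $q$ is a universal homeomorphism, $W=V\times_YS$ for a unique neighbourhood $V$ of $P$ in $P\times_kY$. Put $\widetilde V=V\times_YZ$. This scheme is essentially étale over $P\times\mathbb G_m^2$ and carries an action of $\sigma$.

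Push $\delta$ forward along the finite flat map $W\to V$, pull back to $\widetilde V$, and take the symbol. This gives a form $\omega(\delta)\in\nu(n)(\widetilde V)$ satisfying
$$\sigma\,\omega(\delta)=\omega(\delta),\qquad dh\wedge\omega(\delta)=0.\tag{5.1}$$

The first identity holds because the cycle comes from $V$. The second can be checked in the function field $F$ of a component of $\widetilde V$. There $\omega(\delta)$ is the dlog of a norm from $F(h^{1/p})$. By the projection formula, the product of such a norm with $\{h\}$ is divisible by $p$.

We have
$$\Omega^*_{\widetilde V}=\mathcal O_{\widetilde V}\otimes_{\mathcal O_P}\Omega^*_P\otimes{\textstyle\bigwedge}(da,db).$$
Set $da=db=0$ and restrict the coefficients to the closed subscheme $P_L=\{y=z=0\}$. This defines a map
$$\mathrm{res}:\Omega^n(\widetilde V)\to L\otimes_k\Omega^n(P).$$

**Proposition 5.3.** *If $\omega\in\nu(n)(\widetilde V)$ satisfies (5.1), then $\mathrm{res}(\omega)\in1\otimes\nu(n)(P)$.*

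*Proof.* This can be checked at the generic points of $P$. Let $K$ be the function field of a component, and let $(R,\mathfrak n)$ be the local ring of $\widetilde V$ at $\operatorname{Spec}KL$. Lemma 5.1 applies to $R$.

Choose a $p$-basis $u,v,t_1,\dots,t_r$ of $K$. Adding $a,b$ gives a $p$-basis of $R$. Write $e_g=\operatorname{dlog}g$ for its members, and expand
$$\omega=\sum_If_Ie_I.$$
Every $f\in R$ has a unique expansion
$$f=\sum_m m\,\kappa_m(f)^p,$$
where $m$ runs over the monomials in the $p$-basis with exponents less than $p$. In these coordinates, the Cartier operator on a closed form applies $\kappa_1$ to each coefficient. Hence
$$\kappa_1(f_I)=f_I.\tag{5.2}$$

Put $J=(y^2,z^2)\subset\mathfrak n^2$ and $\mathfrak a=(y^{2p},z^{2p})$. Both ideals are stable under $\sigma$, and $\mathfrak a$ is stable under all derivations. Call an index set $I$ *special* if it contains $u$ and $v$ but neither $a$ nor $b$.

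*Step 1: $f_I\in\mathfrak a$ unless $u,v\in I$.* Write
$$\omega=\omega_0+e_u\omega_u+e_v\omega_v+e_ue_v\omega_{uv},$$
where the four coefficient forms involve neither $e_u$ nor $e_v$. Since $dh=uy^{2p}e_u+vz^{2p}e_v$, the equation $dh\wedge\omega=0$ gives
$$\omega_0=0,\qquad uy^{2p}\omega_v=vz^{2p}\omega_u.$$
The claim follows because $y,z$ is a regular sequence. In particular,
$$\mathrm{res}(\omega)=\sum_{I\text{ special}}\bar f_Ie_I.$$

*Step 2: if $I$ is special and $m=u^iv^j$ with $0\le i,j<p$, then $\overline{\kappa_m(f_I)}\in K$.* Viewed over $R$ through Frobenius, the de Rham complex is a bounded complex of free modules with free cohomology. The Cartier isomorphism therefore induces a $\sigma$-equivariant isomorphism
$$H^n(\Omega_R^*/\mathfrak a\Omega_R^*)\simeq\Omega^n_R/J\Omega^n_R.$$
It is still computed by applying $\kappa_1$ to coefficients. Indeed, the de Rham complex splits according to monomials, and the summands for monomials other than $1$ are contractible.

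By Step 1, the invariant form $m^{-1}\omega$ is closed modulo $\mathfrak a$. Its Cartier image
$$\vartheta=\sum_I\kappa_m(f_I)e_I$$
is therefore $\sigma$-invariant modulo $J$. Again by Step 1, $\vartheta$ is divisible by $e_ue_v$ modulo $J$.

Now $\sigma$ fixes $e_u$, $e_v$ and every $e_{t_l}$. The forms $\sigma e_a$ and $\sigma e_b$ come from $Z$, so they lie in the span of $e_u,e_v,e_a,e_b$. Consequently, for special $I$, the coefficient of $e_I$ in $\sigma\vartheta$ is $\sigma\kappa_m(f_I)$ modulo $J$. Thus
$$\sigma\kappa_m(f_I)-\kappa_m(f_I)\in J\subset\mathfrak n^2,$$
and Lemma 5.1 proves the claim.

Taking $m=1$ and using (5.2), we get $\bar f_I\in K$ for special $I$. So $\mathrm{res}(\omega)\in\Omega^n_K$.

*Step 3: $\mathrm{res}(\omega)$ is closed.* This form is divisible by $e_ue_v$, so only the derivations $\partial/\partial t_l$ contribute to its differential. On $R$ these derivations kill $y$ and $z$, so they commute with reduction modulo $\mathfrak n$.

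In the coefficient of a special $e_I$ in $d\omega$, the contributions of $\partial/\partial u$ and $\partial/\partial v$ lie in $\mathfrak a$, by Step 1. Reducing these coefficients of the equation $d\omega=0$ modulo $\mathfrak n$ gives $d\,\mathrm{res}(\omega)=0$.

*Step 4: $\mathrm{res}(\omega)$ is fixed by the Cartier operator of $K$.* The monomials in $t_1,\dots,t_r,\bar a,\bar b$ with exponents less than $p$ form a basis of $KL$ over $(KL)^p=K^p(u,v)$. Those involving only the $t_l$ span $K$.

Let $I$ be special, and reduce the expansion of $f_I$ modulo $\mathfrak n$. The component of $\bar f_I$ along the basis element $1$ is
$$\sum_{0\le i,j<p}u^iv^j\ \overline{\kappa_{u^iv^j}(f_I)}^{\,p}.$$
By Step 2, the elements raised to the $p$-th power here lie in $K$. So the operator $\kappa_1^K$ of the field $K$ satisfies
$$\kappa_1^K(\bar f_I)=\overline{\kappa_1(f_I)}=\bar f_I.\qquad∎$$

Put $\psi_P(\delta)=\mathrm{res}\,\omega(\delta)$. This is additive, independent of the neighbourhood $W$, and natural in $P$. Symbols with a coordinate equal to $1$ vanish, so $\psi_P$ factors through the projection to $F_{n,S}$. We obtain maps
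$$\psi_P:F^h_{n,S}(P\times_kS)\to\nu(n)(P).$$
The projection formula for symbols gives
$$\psi_{\mathbb G_m\times P}(\mathrm{id}_{\mathbb G}\otimes\delta)=\operatorname{dlog}t\wedge\psi_P(\delta).\tag{5.3}$$

**Lemma 5.4.** *We have $\psi_{\operatorname{Spec}k}(\alpha)=-\operatorname{dlog}u\wedge\operatorname{dlog}v\neq0$.*

*Proof.* The push-forward of $\alpha$ to $Y$ is $p\beta-\xi$. The pullback of $\beta$ to $Z$ is the sum of the graphs of $\sigma^j(a,b)$ for $0\le j<p$. This is an integral cycle, so $p\beta$ has zero symbol in $\nu(2)(Z)$. The symbol of $\xi$ is the dlog of
$$N_{L/k}\{u^{1/p},v^{1/p}\}=\{u,v\}.\qquad∎$$

### 5.4 Proof of Theorem C

We first extend $\psi$ to a map of presheaves on $\mathrm{Sm}_S$.

Let $T$ be smooth and affine over $S$, and let $g:P\to T_s$ be a morphism with $P$ smooth and affine over $k$. By Lemma 4.1(a), $g$ lifts to an $S$-morphism $f:(P\times_kS)^h\to T$. By the same lemma, any two lifts are joined by a lift over $(P\times\mathbb A^1\times_kS)^h$.

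Since $\psi$ is natural and $\nu(n)$ is $\mathbb A^1$-invariant, for $\delta\in F_{n,S}(T)$ the element $\psi_P(f^*\delta)$ is independent of the lift. Define $\Psi_n(\delta)\in\nu(n)(T_s)$ by taking $g=\mathrm{id}$. Independence of the lift gives $\psi_P(f^*\delta)=g^*\Psi_n(\delta)$ in general, and hence naturality in $T$.

The target is a Zariski sheaf, so we obtain maps on all of $\mathrm{Sm}_S$,
$$\Psi_n:F_{n,S}\to i_*\nu(n).$$
By (5.3) they commute with the bonding maps. They therefore define a morphism
$$\Psi:\mathrm M_S\to i_*H\mathbb F_p\quad\text{in }\mathrm{SH}(S).$$

The cycle $\alpha$ defines a class $[\alpha]:\mathbf 1\to\mathbb G_m^{\wedge2}\otimes\mathrm M_S$. By Lemma 5.4, its image under $\Psi$ is nonzero. Since $\Psi$ factors through $i_*i^*\mathrm M_S$, we have $i^*[\alpha]\ne0$.

On the other hand, the base change map $i^*\mathrm M_S\to\mathrm M_k$ sends $i^*[\alpha]$ to $[\alpha_s]$, which is zero by Lemma 5.2. So this map is not an equivalence. It follows that $\mu_S$ is not an equivalence, and by Remark 3.3 localization fails for $i$.

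Finally, $S$ is a local scheme of a normal affine fourfold $X$ over $\mathbb F_p$. By Lemma 2.1, $\mu_X$ is not an equivalence, whereas $\mu$ is an equivalence over $\mathbb A^N_{\mathbb F_p}$. Thus base change fails for every closed embedding $X\to\mathbb A^N_{\mathbb F_p}$. By Remark 3.3, so does localization. ∎
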